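# The spanning ratio of the Delaunay triangulation is $\frac{\pi}{2}\sqrt{d-1}$ in every dimension $d\ge 8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $d\ge 8$, the worst-case spanning ratio of the Delaunay triangulation of a finite point set in $\mathbb R^d$ is exactly $\frac{\pi}{2}\sqrt{d-1}$. In the remaining dimensions we place it between $\frac{\pi}{2}\sqrt{d-1}$ and $\frac{\pi}{2}\sqrt d$, which in $\mathbb R^3$ means between $2.221$ and $2.721$. The upper bound moves two vertices towards each other along a random curve and charges the edges they use to the decrease of a suitable size function. The lower bound comes from small pieces of a lattice placed on a sphere.

## 1 Introduction

Consider a graph whose vertices are points in $\mathbb R^d$ and whose edges are weighted by Euclidean length. Write $\delta(u,w)$ for the length of a shortest path from $u$ to $w$. The graph is a *$t$-spanner* if $\delta(u,w)\le t\,|uw|$ for all vertices $u$ and $w$, and the least such $t$ is its *spanning ratio*, also called its stretch factor. Narasimhan and Smid [1] give a general account of the subject. We study $t_d$, the supremum of the spanning ratios of Delaunay triangulations of finite point sets in $\mathbb R^d$.

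Finding the exact spanning ratio of the Delaunay triangulation is one of the oldest problems on spanners [2]. Chew [3] used points near a circle to show that $t_2\ge\pi/2$. Dobkin, Friedman and Supowit [4] proved an upper bound of about $5.08$. It was lowered to $2.42$ by Keil and Gutwin [5], to $1.998$ by Xia [6], and recently to $1.5949$ by Mo, Cheng and Ding [7]. The conjecture that $t_2=\pi/2$ was refuted by Bose *et al.* [8], and Xia and Zhang [9] showed that $t_2\ge1.5932$. Exact values are known when the empty disk is replaced by certain polygons, such as a triangle [3] or a square [10].

The planar proofs use the two sides of a line, and the literature on higher dimensions is much thinner. Alexander [11] noted in 2020 that even the finiteness of $t_d$ was unknown for $d\ge3$. There are results on averages. The *Voronoi path* of a segment visits the points whose Voronoi cells the segment crosses. De Castro and Devillers [12] showed that in a Poisson point set its expected length is $\sqrt{2d/\pi}+O(d^{-1/2})$ times that of the segment. Edelsbrunner and Nikitenko [13] extended such averages to deterministic point sets. In a related direction, Bose *et al.* [14] proved that the skeleton of a simplicial polyhedron inscribed in a sphere in $\mathbb R^3$ is a $0.999\pi$-spanner. None of these results determines $t_d$ for any $d\ge2$.

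In this paper we determine it in all but six of these dimensions. We prove that
$$t_d=\frac{\pi}{2}\sqrt{d-1}\qquad\text{for every } d\ge8 .$$
Some restriction on $d$ is needed, since the formula is false in the plane. For $3\le d\le7$ we do not find the exact value, but we show that $\frac\pi2\sqrt{d-1}\le t_d\le\frac\pi2\sqrt d$. The same results hold for the skeletons of $d$-dimensional polytopes inscribed in a sphere.

The plan of the upper bound loosely resembles the proof by Bose, Morin, van Renssen and Verdonschot [15] that the $\theta_5$-graph is a spanner. In that graph, heading from one endpoint towards the other can cause long detours. They therefore let both endpoints move. They pay for the edges used with the decrease of a size adapted to the empty regions of the graph, and compare this size with the Euclidean distance only at the end. Our argument is continuous and averaged. Our size is built from empty balls instead of triangles, and we have a differential inequality where they have an inductive step. We use Voronoi paths [4], the lifting map [16], and an averaging over curves in the spirit of the length–area method [17].

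The lower bound extends Chew's example from the circle to the sphere. It uses an exchange argument familiar from discrete convex analysis [18], and diagonally shifted grids as in Chan [19].

## 2 Connectivity

In this section we define the graph, recall why it is connected, and bound the cost of moving through its Voronoi diagram.

Let $P\subset\mathbb R^d$ be finite, with $d\ge2$. For $x\in\mathbb R^d$, let $N(x)$ be the point of $P$ nearest to $x$, with ties broken by a fixed order. The *Delaunay graph* joins $p$ and $q$ if their Voronoi cells share a $(d-1)$-dimensional face $V_{pq}$. Equivalently, some closed ball has $p$ and $q$ on its boundary and contains no other point of $P$. Every Delaunay triangulation of $P$ contains these edges, and in general position it has no others. Our upper bounds hold for this graph, so they need no general position assumption.

The following well-known fact is the simplest example of induction on the size of a pair.

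**Theorem 1.** *The Delaunay graph is connected.*

*Proof.* We show that $u$ and $w$ are connected by induction on $|uw|$. If the closed ball with diameter $uw$ contains no other point, then $uw$ is an edge. Otherwise it contains a point $v$, and both $|uv|$ and $|vw|$ are less than $|uw|$. $\square$

To control lengths, we compare graph distance with a convex function that records the empty balls. Fix a vertex $u$ and define
$$F_0(x)=\delta(u,N(x)),\qquad f_0(x)=\max_{p\in P}\Big(x\cdot p+\frac{1-|p|^2}{2}\Big)=\frac{1+|x|^2-|x-N(x)|^2}{2}.$$
Let $\rho$ be a smooth, even probability density supported in the ball of radius $\eta$ about the origin. Put $F=\rho*F_0$ and $f=\rho*f_0$. Both functions are smooth, and $f$ is convex. Let $H$ be the Hessian of $f$.

**Lemma 2.** *At every point, for every vector $v$ and every $\lambda>0$,*
$$|\nabla F\cdot v|\le\frac12\Big(\lambda\operatorname{tr}H+\frac{v^{\top}Hv}{\lambda}\Big).$$

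*Proof.* For an edge $pq$, let $\nu_{pq}=(q-p)/|pq|$ and $a_{pq}(x)=\int_{V_{pq}}\rho(x-y)\,dy\ge0$, where the integral uses $(d-1)$-dimensional measure. For any function $G$ on $P$, the divergence theorem on each Voronoi cell gives
$$\nabla\big(\rho*(G\circ N)\big)=\sum_{pq}a_{pq}\,\big(G(q)-G(p)\big)\,\nu_{pq},$$
with one term per edge. Taking $G=\delta(u,\cdot)$ yields
$$|\nabla F\cdot v|\le\sum_{pq} a_{pq}|pq|\,|\nu_{pq}\cdot v|.$$
Since $\nabla f=\rho*N$, taking the coordinates as $G$ yields
$$H=\sum_{pq}a_{pq}|pq|\,\nu_{pq}\nu_{pq}^{\top}.$$
The lemma now follows from $|\nu\cdot v|\le\frac12\big(\lambda+(\nu\cdot v)^2/\lambda\big)$. $\square$

## 3 Spanning ratio

In this section we prove both upper bounds. Given vertices $u$ and $w$, we choose coordinates and scale so that $u=-e$ and $w=e$, where $e=(1,0,\dots,0)$. We define $F$ and $f$ in these coordinates. We take $\eta$ so small that the balls of radius $2\eta$ about $u$ and $w$ lie inside their Voronoi cells.

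Then $F(u)=0$ and $F(w)=\delta(u,w)$. Within distance $\eta$ of $u$ or $w$ we have $f(x)=|x_1|\le(1+|x|^2)/2$. Everywhere we have $f(x)\le(1+|x|^2+\eta^2)/2$. Hence
$$f(x)\le\tfrac12\big(1+|x|^2\big)+\tfrac12\min\big(\eta^2,\ |x-u|^2,\ |x-w|^2\big).\tag{1}$$
Because $P$ is finite, $\nabla f$, $H$ and $f-x\cdot\nabla f$ are bounded on $\mathbb R^d$ for fixed $\eta$. All random variables below have finite second moments. These facts justify differentiating under expectations, and exchanging expectations with integrals over compact subintervals of $(0,\pi)$.

**The curve.** The shape of our curve is governed by the function
$$T(\theta)=\frac{\pi-(\pi-2\theta)\cos\theta}{\sin\theta}-2,\qquad 0<\theta<\pi .$$
Primes denote derivatives with respect to $\theta$. The next lemma is proved in Appendix A.

**Lemma 3.** *The function $T$ is positive, tends to $0$ at both ends of $(0,\pi)$, and has bounded derivative. Moreover,*
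$$T''+T'\cot\theta=\frac{T}{\sin^2\theta}-2\qquad\text{and}\qquad\frac{T^2}{\sin^2\theta}-\frac{T'^2}{2}\ge\frac{\pi^2}{8}.$$

We use independent random variables $\xi\in\mathbb R^d$ and $X>0$, and constants $m$ and $\beta$. They are chosen in one of two ways.

- **Case 1 (any $d$).** The vector $\xi$ is Gaussian with mean $0$ and covariance $I/d$, and $X=1$. We set $m=d$ and $\beta=0$.
- **Case 2 ($d\ge8$).** The vector $\xi$ is a uniformly random unit vector orthogonal to $e$, and $\Pr(X>t)=\big(\frac{2}{3t}\big)^3$ for $t\ge\frac23$. We set $m=d-1$ and $\beta=1/m$.

In both cases $\mathbb E\xi=0$, $\mathbb E|\xi|^2=1$ and $\mathbb EX=1$. Put $\kappa=1-\beta$ and define
$$n(\theta)=e\cos\theta+\xi\sin\theta,\qquad z(\theta)=\frac{X\,T(\theta)}{\kappa},\qquad \gamma(\theta)=\frac{n(\theta)}{1+z(\theta)} .$$
As $\theta$ grows from $0$ to $\pi/2$, the points $\gamma(\pi-\theta)$ and $\gamma(\theta)$ leave $u$ and $w$ and meet.

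**The size of a pair.** For a real variable $z>-1$, write $s=1+z$ and let
$$h(z,\theta)=s\,\mathbb E_\xi\, f\big(n(\theta)/s\big).$$
Subscripts on $h$ denote partial derivatives. For fixed $X$, let $\hat h(\theta)=h(z(\theta),\theta)$. Evaluating the partial derivatives at $(z(\theta),\theta)$, put
$$\psi(\theta)=\kappa\,\hat h'+2\beta\,h_\theta+\kappa\,(\hat h-1)\cot\theta .$$
We define the *size* of the random pair $\gamma(\pi-\theta),\gamma(\theta)$ to be
$$S(\theta)=\frac1\pi\Big(2(\pi-2\theta)+\mathbb E_X\big[\psi(\pi-\theta)-\psi(\theta)\big]\Big).$$
The size is $0$ when the two points meet, and we will see that it starts at $|uw|$. The next lemma shows that the change in size pays for each step, up to a remainder.

**Lemma 4.** *For fixed $X$ and $0<\theta<\pi$,*
$$\mathbb E_\xi\big|(F\circ\gamma)'\big|\le\frac{\sqrt m}{2}\,\big(2+\psi'+R\big),$$
*where*
$$R=\Big(2+\frac{\kappa}{\sin^2\theta}\Big)(h-1-z\,h_z)+2(X-1)\,h_z+\beta\,(s^2+z'^2)\,h_{zz}.$$

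*Proof.* In this proof, expectations are over $\xi$, and $\nabla f$ and $H$ are evaluated at $n/s$. Lemma 2 with $v=\gamma'$ and $\lambda=1/(s\sqrt m)$ bounds the left-hand side by $\frac{\sqrt m}2J$, where
$$J=\frac{\mathbb E\operatorname{tr}H}{ms}+s\,\mathbb E\big[\gamma'^{\top}H\gamma'\big].$$
We show that $J=2+\psi'+R$.

Let $g=h-s\,h_z$. Differentiating $h$ and using $n''=-n$ gives
$$g=\mathbb E[n\cdot\nabla f],\qquad h_\theta=\mathbb E[n'\cdot\nabla f],$$
$$h_{zz}=\frac{\mathbb E[n^{\top}Hn]}{s^3},\qquad h_{z\theta}=-\frac{\mathbb E[n^{\top}Hn']}{s^2},\qquad h_{\theta\theta}+g=\frac{\mathbb E[n'^{\top}Hn']}{s}.\tag{2}$$
Since $\gamma'=n'/s-z'n/s^2$, we obtain
$$s\,\mathbb E\big[\gamma'^{\top}H\gamma'\big]=g+h_{\theta\theta}+2z'h_{z\theta}+z'^2h_{zz}.\tag{3}$$
Next we claim that
$$\frac{\mathbb E\operatorname{tr}H}{ms}=g+\kappa\,h_\theta\cot\theta+\beta\,(h_{\theta\theta}+s^2h_{zz}).\tag{4}$$
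Put $r=(\sin\theta)/s$. Because $\xi=n\sin\theta+n'\cos\theta$, we have
$$\mathbb E[\xi\cdot\nabla f]/r=s\,(g+h_\theta\cot\theta).$$

*Case 1.* Gaussian integration by parts gives $\mathbb E[\xi\cdot\nabla f]=\frac rd\,\mathbb E\operatorname{tr}H$. This is (4).

*Case 2.* The vectors $n$ and $n'$ are orthonormal. Let $\operatorname{tr}_\perp H$ be the trace of $H$ over their orthogonal complement. On the unit sphere of $e^\perp$, the function $\xi\mapsto f(n/s)$ has spherical Laplacian $r^2\operatorname{tr}_\perp H-(d-2)\,r\,\xi\cdot\nabla f$. This Laplacian has mean zero, so
$$\mathbb E\operatorname{tr}_\perp H=(m-1)\,s\,(g+h_\theta\cot\theta).$$
Adding the terms for $n$ and $n'$ from (2) proves (4).

We now sum (3) and (4). Along the curve we have $\hat h''=h_{\theta\theta}+2z'h_{z\theta}+z'^2h_{zz}+z''h_z$ and $(h_\theta)'=h_{\theta\theta}+z'h_{z\theta}$. As $\kappa+\beta=1$, the sum is
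$$J=\kappa\,(\hat h''-z''h_z)+2\beta\,(h_\theta)'+\beta\,(s^2+z'^2)\,h_{zz}+\kappa\,h_\theta\cot\theta+2g .$$
From $h_\theta=\hat h'-z'h_z$ we get
$$h_\theta\cot\theta=\big((\hat h-1)\cot\theta\big)'+\frac{h-1}{\sin^2\theta}-z'h_z\cot\theta .$$
Therefore
$$J=\psi'+\beta\,(s^2+z'^2)\,h_{zz}+\frac{\kappa\,(h-1)}{\sin^2\theta}+2h-2(1+z)\,h_z-\kappa\,(z''+z'\cot\theta)\,h_z .$$
By Lemma 3, $\kappa\,(z''+z'\cot\theta)=\kappa z/\sin^2\theta-2X$. Substituting this gives $J=2+\psi'+R$. $\square$

On average, the remainder contributes no more than an error due to smoothing.

**Lemma 5.** *For $0<\theta<\pi$, we have $\mathbb E_XR\le3\min(1,\ \eta^2/\sin^2\theta)$.*

*Proof.* Let $A=2+\kappa/\sin^2\theta$, so that $0<A\le3/\sin^2\theta$. We have $\mathbb E|n|^2=1$ and $\mathbb E|n\mp e|^2=2\mp2\cos\theta$. Hence (1) gives
$$h(0,\theta)-1\le\min\big(\eta^2/2,\ 1-|\cos\theta|\big)\le\min(\eta^2,\ \sin^2\theta).$$
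It thus suffices to prove that $\mathbb E_XR\le A\,(h(0,\theta)-1)$.

Put $b=T/\kappa$, so that $z=bX$, and let $k(t)=h_{zz}(bt,\theta)$. By (2) and the convexity of $f$, we have $k\ge0$. Integrating in the first variable of $h$ gives
$$h-z\,h_z=h(0,\theta)-b^2\int_0^X t\,k(t)\,dt,\qquad h_z=h_z(0,\theta)+b\int_0^Xk(t)\,dt.\tag{5}$$

*Case 1.* Here $X=1$ and $\beta=0$, so $R=A\,(h-1-z\,h_z)$. The first identity in (5) proves the claim.

*Case 2.* Let $p$ be the density of $X$. From (5) and $\mathbb EX=1$ we get
$$\mathbb E_XR=A\,(h(0,\theta)-1)-\int_0^\infty W(t)\,k(t)\,dt,$$
where
$$W(t)=A\,b^2t\Pr(X>t)-2b\,\mathbb E\big[(X-1)\mathbf 1_{X>t}\big]-\beta\big((1+bt)^2+b'^2t^2\big)\,p(t).$$
We show that $W\ge0$. For $t<2/3$, the last two terms vanish. For $t\ge2/3$, we have
$$\mathbb E[X\mathbf 1_{X>t}]=\tfrac32\,t\Pr(X>t)\qquad\text{and}\qquad p(t)=\tfrac3t\Pr(X>t).$$
Consequently
$$\frac{\kappa\,W(t)}{\Pr(X>t)}=t\left[\Big(2-\frac\beta\kappa\Big)T^2-3T+\frac{T^2}{\sin^2\theta}-\frac{3\beta}{\kappa}\,T'^2\right]+(2-6\beta)\,T-\frac{3\beta\kappa}{t}.$$
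Since $d\ge8$, we have $\beta\le1/7$ and $\beta/\kappa\le1/6$. By Lemma 3 and the inequality $\pi^2/8>27/22$, the expression in square brackets is at least
$$\frac{11}{6}T^2-3T+\frac{27}{22}=\frac{11}{6}\Big(T-\frac9{11}\Big)^2\ge0 .$$
Using $t\ge2/3$, we conclude that
$$\frac{\kappa\,W(t)}{\Pr(X>t)}\ \ge\ \frac{11}{9}\Big(T-\frac9{11}\Big)^2+\frac87\,T-\frac9{14}\ =\ \frac{11}{9}T^2-\frac67\,T+\frac{27}{154}.$$
This quadratic has discriminant $\frac{36}{49}-\frac67<0$, so it is positive. $\square$

It remains to add up the steps and compare the size with the Euclidean distance.

**Theorem 6.** *The Delaunay graph of a finite point set in $\mathbb R^d$ has spanning ratio at most $\frac\pi2\sqrt d$. If $d\ge8$, its spanning ratio is at most $\frac\pi2\sqrt{d-1}$.*

*Proof.* Let $c=\frac\pi2\sqrt m$ and $0<\theta\le\pi/2$. We integrate Lemmas 4 and 5 from the meeting point towards both ends, that is, over $[\theta,\pi-\theta]$. This gives
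$$\mathbb E\big[F(\gamma(\theta))-F(\gamma(\pi-\theta))\big]\le c\cdot S(\theta)+E_\eta,\tag{6}$$
where
$$E_\eta=\frac{3\sqrt m}{2}\int_0^\pi\min\Big(1,\frac{\eta^2}{\sin^2t}\Big)\,dt.$$

Now let $\theta\to0$. Since $F$ is bounded and continuous, the left-hand side of (6) tends to $F(w)-F(u)=\delta(u,w)$.

For the right-hand side, recall that $f(x)=|x_1|$ near $u$ and $w$. Together with $\mathbb E\xi=0$, this shows that $h=1$ and $h_z=h_\theta=0$ at both $(0,0)$ and $(0,\pi)$. For fixed $X$, the derivative $z'$ is bounded. Hence $\hat h\to1$ and $\hat h'\to0$ at both ends of $(0,\pi)$. The mean value theorem then gives $(\hat h-1)\cot\theta\to0$, so $\psi\to0$ at both ends.

Since $h_z$ and $h_\theta$ are bounded, $|\hat h'|$ is at most a constant times $1+X$. By the mean value theorem, so is $|\psi|$. Dominated convergence now yields $S(\theta)\to2=|uw|$.

Thus $\delta(u,w)\le c\,|uw|+E_\eta$. Finally, $E_\eta\to0$ as $\eta\to0$. Case 1 gives the first bound and Case 2 gives the second. $\square$

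## 4 Lower bound

In this section we show that the second bound of Theorem 6 cannot be improved. Let $d\ge2$ and $m=d-1$, and let $\mathbb S$ be the unit sphere in $\mathbb R^d$. We place points on $\mathbb S$ so that a path from $e$ to $-e$ must zigzag, advancing along the meridians by only about $1/\sqrt m$ of its length.

We first identify the possible edges. Given a finite set $P\subset\mathbb S$, call a pair of distinct points $p,q\in P$ *admissible* if there is a nonzero polynomial
$$G(x)=\alpha x_1^2+b\cdot x+c,\qquad\alpha\ge0,$$
that is nonnegative on $P$ and vanishes at $p$ and $q$.

**Lemma 7.** *There are arbitrarily small perturbations of $P$ into general position for which every Delaunay edge comes from an admissible pair.*

*Proof.* Multiply all first coordinates by $1+\tau$, for a small $\tau>0$. Suppose that a nonzero polynomial $\alpha|y|^2+b\cdot y+c$ with $\alpha\ge0$ is nonnegative on the stretched set and vanishes at two of its points. The image $y$ of $x\in\mathbb S$ satisfies $|y|^2=1+(2\tau+\tau^2)x_1^2$, so these two points come from an admissible pair.

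The coefficient vector of such a polynomial can be normalized to length one. By compactness, a pair with no such polynomial still has none after a sufficiently small further perturbation. Every Delaunay edge has one, given by its empty ball. $\square$

**Lemma 8.** *If $p,q$ is admissible, there are $y\in\mathbb S$ and $\alpha\in[0,1]$ such that $p$ and $q$ both minimize $Q(x-y)$ over $x\in P$, where $Q(v)=\alpha v_1^2+(1-\alpha)|v|^2$.*

*Proof.* Let $y$ minimize $G$ on $\mathbb S$. Then $\nabla G(y)=-2\lambda y$ for some $\lambda$, so for $x\in\mathbb S$,
$$G(x)-G(y)=\alpha\,(x_1-y_1)^2+\lambda\,|x-y|^2 .$$
We claim that $\lambda\ge0$. If $y\ne\pm e$, take $x\ne y$ with $x_1=y_1$. If $y=\pm e$, then $(x_1-y_1)^2=|x-y|^4/4$, and we let $x\to y$.

The polynomial $G$ vanishes at $p$ but not on all of $\mathbb S$, so $\alpha+\lambda>0$. Scaling $G$ makes $\alpha+\lambda=1$. $\square$

Next we describe the lattice. Fix $0<\varepsilon<1$ and let $a=(1,\dots,1)/\sqrt m\in\mathbb R^m$. Let $\Lambda$ be obtained from $\mathbb Z^m$ by stretching by a factor $1+\varepsilon$ in direction $a$.

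**Lemma 9.** *Let $\Gamma(v)=\lambda_1(a\cdot v)^2+\lambda_2|v|^2+L(v)$, where $L$ is linear and $\lambda_1,\lambda_2\ge0$ are not both zero. Suppose that $\Gamma\ge0$ on $\Lambda$, and that $\Gamma(v)=0$ for a nonzero $v\in\Lambda$. Then $|a\cdot v|\le(1+\varepsilon)|v|/\sqrt m$.*

*Proof.* The images $b_1,\dots,b_m$ of the standard basis satisfy $a\cdot b_i=(1+\varepsilon)/\sqrt m$. They also satisfy $|b_i|^2=1+\mu$ and $b_i\cdot b_j=\mu$ for $i\ne j$, where $\mu=(2\varepsilon+\varepsilon^2)/m$. Write $v=\sum k_ib_i$ and $k=\sum k_i$. Since $|v|\ge1$, it suffices to show that $|k|\le1$.

Suppose that $k\ge2$, the case $k\le-2$ being symmetric. Choose $i$ with $k_i\ge1$. Then
$$b_i\cdot(v-b_i)=k_i-1+\mu(k-1)>0\qquad\text{and}\qquad(a\cdot b_i)\,\big(a\cdot(v-b_i)\big)>0 .$$
Hence $\Gamma(b_i)+\Gamma(v-b_i)<\Gamma(v)=0$, a contradiction. $\square$

**The point set.** Let $M$ be an integer that is large in terms of $d$ and $\varepsilon$. Constants in $O(\cdot)$ may depend on $d$ and $\varepsilon$. Put
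$$\omega=(\pi-2\varepsilon)M^{-4},\qquad \ell=M^{-6},\qquad K=2\sqrt m .$$
For $x\in\mathbb S$, let $\theta(x)=\arccos x_1$. For $0\le i<M^4$, *band* $i$ consists of the points with $\varepsilon+i\omega\le\theta<\varepsilon+(i+1)\omega$. The *walls* of band $i$ are the hyperplanes $x_k=j/M^2$, where $1\le k\le d$ and $j\equiv i\pmod M$. They cut space into half-open cubes of side $1/M$. The nonempty intersections of these cubes with band $i$ are called *patches*.

In each patch $A$ choose a point $o$. Choose a linear isometry $\iota$ from $\mathbb R^m$ to the tangent space at $o$ that sends $a$ to the direction of increasing $\theta$. For $|v|\le1/2$, define
$$\phi_A(v)=\iota v+\sqrt{1-|v|^2}\;o .$$
Let $P_A$ be the set of points of $A$ of the form $\phi_A(\ell v)$ with $v\in\Lambda$.

Start with the poles $\pm e$ and all the sets $P_A$. As long as some point of $\mathbb S$ is at distance more than $K\ell$ from the current set, add it. This process terminates, and we call the result $P$.

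Every point of $\mathbb R^m$ is within $\sqrt m$ of $\Lambda$, and $\phi_A$ is 2-Lipschitz. So if the closed $K\ell$-neighbourhood of a point of $\mathbb S$ lies in $A$, that neighbourhood already meets $P_A$, and the point is never added. It follows that
$$\text{a point of $P$ whose closed $K\ell$-neighbourhood in $\mathbb S$ lies in $A$ belongs to $P_A$.}\tag{7}$$

Now let $p,q$ be admissible, with $Q$ and $y$ as in Lemma 8. Some point of $P$ is within $K\ell$ of $y$, and $v_1^2\le Q(v)\le|v|^2$. Therefore
$$Q(p-y)=Q(q-y)\le K^2\ell^2\qquad\text{and}\qquad|p_1-q_1|\le2K\ell.\tag{8}$$
Let $\vartheta$ be $\theta$ truncated to the interval $[\varepsilon,\pi-\varepsilon]$. It is a Lipschitz function of $x_1$, so (8) implies $|\vartheta(p)-\vartheta(q)|=O(\ell)$.

Call a point *deep* if its closed $M^{-5}$-neighbourhood in $\mathbb S$ lies in a single patch.

**Lemma 10.** *If $M$ is large enough, every admissible pair $p,q$ with $p$ deep satisfies*
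$$|\vartheta(p)-\vartheta(q)|\le\frac{1+2\varepsilon}{\sqrt m}\,|pq| .$$

*Proof.* Suppose that there are counterexamples for a sequence $M\to\infty$. They have $|pq|=O(\ell)$. Since $\ell=o(M^{-5})$, property (7) shows that $p$ and $q$ belong to the same set $P_A$. Write $p=\phi_A(\ell v_0)$ and $q=\phi_A(\ell(v_0+v))$, with $v_0,v\in\Lambda$. The map $\phi_A$ does not decrease distances, so $0<|v|=O(1)$.

Take $Q$ and $y$ from Lemma 8, and write $Q(\cdot,\cdot)$ for the associated bilinear form. The function
$$\frac{Q(x-y)-Q(p-y)}{\ell^2}=Q\Big(\frac{x-p}{\ell}\Big)+2\,Q\Big(\frac{x-p}{\ell},\frac{p-y}{\ell}\Big)\tag{9}$$
is nonnegative on $P$ and vanishes at $q$. By (8) and the Cauchy–Schwarz inequality, the linear form $Q(\cdot,(p-y)/\ell)$ has norm at most $K$. Pass to a subsequence on which $v$ is constant and on which $o$, $\iota$, $\alpha$ and this linear form converge.

Fix $\tilde v\in\Lambda$. Since $p$ is deep, the point $x=\phi_A(\ell(v_0+\tilde v))$ belongs to $P$ for large $M$. Within distance $O(1/M)$ of the origin, the derivative of $\phi_A$ is $\iota+O(1/M)$. Hence $(x-p)/\ell$ tends to $\iota\tilde v$, where $o$, $\iota$ and $\alpha$ now denote the limits. The first coordinate of $\iota\tilde v$ is $-(a\cdot\tilde v)\sin\theta(o)$. So (9) tends to
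$$\Gamma(\tilde v)=\alpha\sin^2\theta(o)\,(a\cdot\tilde v)^2+(1-\alpha)\,|\tilde v|^2+L(\tilde v),$$
with $L$ linear. This function is nonnegative on $\Lambda$ and vanishes at $v$. Since $\sin\theta(o)\ge\sin\varepsilon>0$, Lemma 9 applies. We obtain
$$\frac{|\vartheta(p)-\vartheta(q)|}{|pq|}\longrightarrow\frac{|a\cdot v|}{|v|}\le\frac{1+\varepsilon}{\sqrt m},$$
a contradiction. $\square$

A path could try to avoid deep points by following the walls. The shifts between the bands prevent this.

**Theorem 11.** *For every $d\ge2$, we have $t_d\ge\frac\pi2\sqrt{d-1}$, even for point sets in general position.*

*Proof.* Consider a path from $e$ to $-e$ whose edges are admissible pairs of $P$. For large $M$, each edge changes $\vartheta$ by at most $M^{-5}$.

The *core* of a band is obtained by shortening its range of $\theta$ by $2M^{-5}$ at each end. For band $i$, take the first vertex of the path whose angle is above the range of the core. Then take the last earlier vertex whose angle is below that range. The vertices strictly between these two form a subpath $\Pi_i$ in the core, along which $\vartheta$ increases by at least $\omega-6M^{-5}$. No edge can jump the gap between two cores, so these subpaths are disjoint and occur in the order of the bands.

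Group the bands into $M^3$ blocks of $M$ consecutive bands. For each block, consider the part of the path from the start of its first subpath $\Pi_i$ to the end of its last. We claim that this part has length at least
$$(M-d)\,(\omega-6M^{-5})\,\frac{\sqrt m}{1+2\varepsilon}.\tag{10}$$

*Case (a): the part has length at least $1/(4M^2)$.* The quantity (10) is less than $\pi\sqrt m/M^3$, so the claim holds for large $M$.

*Case (b): the part is shorter.* Its vertices and their $M^{-5}$-neighbourhoods then lie in a ball of diameter less than $M^{-2}$. For each coordinate $k$, this ball meets at most one hyperplane $x_k=j/M^2$ with $j\in\mathbb Z$. Each such hyperplane is a wall of exactly one band in the block. So for at least $M-d$ bands $i$ in the block, the ball meets no wall of band $i$, and all vertices of $\Pi_i$ are deep. Applying Lemma 10 to the edges of these subpaths proves the claim.

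The whole path therefore has length at least $M^3$ times (10). As $M\to\infty$, this bound tends to $(\pi-2\varepsilon)\sqrt m/(1+2\varepsilon)$, while the endpoints are at distance $2$.

For fixed $M$ there are finitely many simple paths, and their lengths depend continuously on the points. Lemma 7 thus transfers the bound, with arbitrarily small loss, to Delaunay triangulations in general position. Letting $M\to\infty$ and then $\varepsilon\to0$ completes the proof. $\square$

**Corollary 12.** *For $d\ge2$, the supremum of the spanning ratios of skeletons of $d$-dimensional polytopes inscribed in a sphere lies between $\frac\pi2\sqrt{d-1}$ and $\frac\pi2\sqrt d$. For $d\ge8$ it equals $\frac\pi2\sqrt{d-1}$.*

*Proof.* The Voronoi cells of points on $\mathbb S$ are the normal cones of their convex hull. Their Delaunay graph is therefore the skeleton of the hull, and Theorem 6 applies. Conversely, every edge of the hull is an admissible pair with $\alpha=0$, so the proof of Theorem 11 applies. $\square$

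## 5 Conclusions

Theorems 6 and 11 show that the worst-case spanning ratio of the Delaunay triangulation in $\mathbb R^d$ is exactly $\frac\pi2\sqrt{d-1}$ for all $d\ge8$. In these dimensions the worst case is approached by points arbitrarily close to a sphere, with two antipodal endpoints. The factor $\pi/2$ is the cost of going around the sphere, and the factor $\sqrt{d-1}$ is the cost of zigzagging on it.

For $3\le d\le7$, our bounds differ by a factor of $\sqrt{d/(d-1)}$, and the exact value remains open. The assumption $d\ge8$ is used only to show that $W\ge0$ in Lemma 5. Since $t_2>\pi/2$, it is natural to ask for the smallest dimension in which $t_d=\frac\pi2\sqrt{d-1}$. In particular, is $t_3=\pi/\sqrt2$?

## A Proof of Lemma 3

Since $T(\pi-\theta)=T(\theta)$, it suffices by continuity to consider $0<\theta<\pi/2$. Write $\sigma=\sin\theta$ and $c=\cos\theta$. We have
$$\sigma T=\int_0^\theta(\pi-2t)\sin t\,dt .$$
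Thus $T>0$, and $T/\sigma\to\pi/2$ as $\theta\to0$. Differentiating gives $T'+T\cot\theta=\pi-2\theta$, so $T'$ is bounded. Differentiating once more gives the differential equation in the lemma.

For the inequality, let $D=2T^2-\sigma^2T'^2$. We must show that $D\ge\pi^2\sigma^2/4$. Both sides tend to $0$ as $\theta\to0$, so it suffices to prove that $D'\ge\pi^2\sigma c/2$.

The differential equation gives $D'=2T'(T+2\sigma^2)$. Put $\alpha=(\pi-2\theta+2\sigma c)/\pi$. Then $\alpha'=-4\sigma^2/\pi$, so $\alpha$ decreases from $1$ to $0$. Direct substitution shows that
$$T'=\frac{\pi(\alpha-c)}{\sigma^2}\qquad\text{and}\qquad T+2\sigma^2=\frac{\pi(1-c\alpha)}{\sigma}.$$
Hence
$$D'=\frac{2\pi^2(\alpha-c)(1-c\alpha)}{\sigma^3}=\frac{\pi^2}{2c\,\sigma^3}\Big(\sigma^4-(1+c^2-2c\alpha)^2\Big).$$
As $\sigma^4-\sigma^6=\sigma^4c^2$, it is enough to prove that
$$0\le1+c^2-2c\alpha\le\sigma^3 .$$
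The first inequality follows from $\alpha\le1$. The second says that
$$\Delta=\alpha-\frac{1+c^2-\sigma^3}{2c}$$
is nonnegative. The function $\Delta$ tends to $0$ at both $\theta=0$ and $\theta=\pi/2$, and
$$\Delta'=\sigma^2\Big(\frac32-\frac4\pi-\frac{\sigma}{2(1+\sigma)}\Big).$$
The factor in parentheses is decreasing in $\theta$. So $\Delta$ first increases and then decreases, which proves that $\Delta\ge0$. $\square$
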